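\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Zc}{Z_{\mathrm c}}
\newcommand{\core}{\mathrm c}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbb M}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\title[Quotients of subspaces of noncommutative \(L_p\)-spaces]
{Hyperfinite \(L_p\)-spaces, \(1<p\ne2<\infty\), as quotients of subspaces
of noncommutative \(L_p\)-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
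\begin{abstract}
Let \(1<p<\infty\), \(p\ne2\), and let \(M,N\) be von Neumann algebras
with separable preduals, with \(M\) hyperfinite. If \(L_p(M)\) is
isomorphic to a quotient of a subspace of \(L_p(N)\), then it is
isomorphic to a complemented subspace of \(L_p(N)\). In particular, the
embedding diagram of Haagerup, Rosenthal and Sukochev remains valid for
\(p>2\).
\end{abstract}
\maketitle

\section{Introduction}

A subquotient of a Banach space is a quotient of one of its closed
subspaces. For \(1<p<\infty\), \(p\ne2\), an \(L_p\)-space has many
subquotients that are not subspaces. For example, \(\ell_r\) is a
subquotient of \(\ell_p\oplus\ell_2\) whenever \(r\) lies between \(2\)
and \(p\) \cite{Rosenthal}. This leads to the question of when one
noncommutative \(L_p\)-space is a subquotient of another.
Few obstructions are known. Pisier~\cite{Pisier} proved that the
Schatten class \(\mathcal C_p\) is not a subquotient of a uniformly
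convex Banach lattice. Haydon, Odell and
Schlumprecht~\cite[Proposition~7.2]{HOS} showed that \(\ell_p(\ell_2)\)
is not a subquotient of \(\ell_p\oplus\ell_2\); see also \cite{JO}.

The corresponding question for subspaces has a longer history.
Haagerup, Rosenthal and Sukochev~\cite[Theorem~5.1]{HRS} found the
thirteen isomorphism types of separable infinite-dimensional
\(L_p\)-spaces of hyperfinite semifinite algebras. For \(p<2\), they
described all embeddings between these spaces by a Hasse diagram
\cite[Figure~1]{HRS}. Their main obstruction has no analogue for
\(p>2\) \cite[Section~1]{HRS}. In that range it is known that
\(\mathcal C_p\) does not embed into \(L_p(0,1)\) \cite{McCarthy}, or
into the \(L_p\)-space of any finite algebra \cite{Sukochev}, and that
\(L_p(0,1)\) does not embed into \(\mathcal C_p\)
\cite[Theorem~6]{AL}. To our knowledge, the full diagram has not been
determined for \(p>2\).

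Huang and Sukochev~\cite{HuangSukochev} proved that, for \(p<2\), no
type~III \(L_p\)-space embeds into a semifinite one. In the same range,
Gao, Huang and Zhu~\cite[Theorem~1.1]{GHZ} characterized embeddings
between hyperfinite type~III \(L_p\)-spaces by maps of flows of weights;
see also \cite{GH}, and \cite{HM} for completely bounded isomorphisms
of preduals. For \(p>2\), duality turns these results into statements
about quotients. They give no information about subquotients.
Indeed, for \(p<2\), Xu~\cite{Xu} exhibited operator space subquotients
of \(\mathcal C_p\) that embed completely isomorphically into a
type~III \(L_p\)-space but into no semifinite one.

In this paper we answer the subquotient question for hyperfinite
algebras and arbitrary targets. Theorem~\ref{thm:main} shows that the
subquotient relation reduces to complemented embedding, and
Theorem~\ref{thm:criterion} decides it in terms of the algebras.
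As consequences, we determine the diagram of the thirteen spaces for
\(p>2\) (Corollary~\ref{cor:diagram}) and show that the \(L_p\)-space of
a type~III factor is never a subquotient of a semifinite \(L_p\)-space
(Corollary~\ref{cor:semifinite}).

A subquotient comes with no linear map between the two spaces, in either
direction. We construct instead a completely positive map at the level
of \(L_{p/2}\). For embeddings of function spaces, positive maps obtained
from square functions go back to Johnson, Maurey, Schechtman and
Tzafriri~\cite{JMST}. The lifting of sign averages in
Lemma~\ref{lem:lifting} is a standard device from the theory of
\(K\)-convexity. To pass from a map of flows back to an embedding, we
use \cite[Lemma~3.1 and Proposition~3.2]{GHZ}.

All von Neumann algebras below have separable preduals, and \(L_p(M)\)
is the Haagerup space, with trace functional \(\tr\) on \(L_1(M)\)
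\cite{PX}. We write \(X\prec Y\) if \(X\) is isomorphic to a subquotient
of \(Y\), and \(X\simeq Y\) if \(X\) and \(Y\) are isomorphic.
The relation \(\prec\) is transitive. For reflexive spaces, \(X\prec Y\)
if and only if \(X^*\prec Y^*\).
Let \(R\) be the hyperfinite \(\mathrm{II}_1\) factor, and put
\(L_\infty=L_\infty(0,1)\) and \(\mathbb K=\bigoplus_{n\ge1}\M_n\).
An algebra is atomic if it is a direct sum of type~I factors. It is
subhomogeneous, of degree at most \(k\), if it is a direct sum of
algebras of types \(\mathrm I_1,\ldots,\mathrm I_k\).

We denote by \(\core(M)\) the continuous core, by \(\theta\) the dual
action, and by \(\Zc(M)\) the center of \(\core(M)\). The flow of weights
is \(\F(M)=(\Zc(M),\theta)\). As in \cite{GHZ}, the notation
\(\F(N)\to\F(M)\) means that some normal unital positive map
\(\Zc(N)\to\Zc(M)\) commutes with \(\theta\). We call such a map an
equivariant Markov map.

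\begin{theorem}\label{thm:main}
Let \(1<p<\infty\), \(p\ne2\), let \(M\) be hyperfinite, and let \(N\)
be arbitrary. The following conditions are equivalent.
\begin{enumerate}
\item \(L_p(M)\) is isomorphic to a quotient of a subspace of \(L_p(N)\).
\item \(L_p(M)\) is isomorphic to a subspace of \(L_p(N)\).
\item \(L_p(M)\) is isomorphic to a quotient of \(L_p(N)\).
\item \(L_p(M)\) is isomorphic to a complemented subspace of \(L_p(N)\).
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:criterion}
Let \(1<p<\infty\), \(p\ne2\), and let \(N\) be arbitrary.
\begin{enumerate}
\item Let \(M\) be one of the seven algebras in the table below. Then
\(L_p(M)\prec L_p(N)\) if and only if \(N\) is not of the excluded form
in the same row, where zero summands are allowed.
\[
\begin{array}{c|l|l}
 \text{row}&M&\text{excluded form of }N\\ \hline
 1&L_\infty&\text{atomic}\\
 2&\mathbb K&\text{subhomogeneous}\\
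 3&L_\infty\bar\otimes\mathbb K&\text{atomic}\oplus\text{subhomogeneous}\\
 4&R&\text{type I}\\
 5&B(\ell_2)&\text{finite}\\
 6&L_\infty\bar\otimes B(\ell_2)&\text{finite}\oplus\text{atomic}\\
 7&R\bar\otimes B(\ell_2)&\text{finite}\oplus\text{type I}
\end{array}
\]
\item Let \(M\) be a nonzero hyperfinite algebra of type III. Then
\(L_p(M)\prec L_p(N)\) if and only if \(\F(N)\to\F(M)\).
\end{enumerate}
In both parts, if \(L_p(M)\prec L_p(N)\), then \(L_p(M)\) is isometric
to a \(1\)-complemented subspace of \(L_p(N)\).
\end{theorem}

\section{Recovering a completely positive map from a subquotient}
\label{sec:positive}

\subsection{Lifting square functions}
In Sections~\ref{sec:positive}--\ref{sec:flows}, we fix \(2<p<\infty\),
put \(q=p/2\), and let \(q'\) be the conjugate exponent of \(q\).
We write \(|x|^2=x^*x\). Let \(W\) be any von Neumann algebra, and let
\((\varepsilon_\alpha)\) be independent uniform signs. The noncommutative
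Khintchine inequality \cite{LP}, \cite[Section~6]{PX} gives a constant
\(\kappa=\kappa(p)\ge1\) such that every finite family
\((x_\alpha)\subset L_p(W)\) satisfies
\begin{equation}\label{eq:khintchine}
 \Bigl\|\sum_\alpha|x_\alpha|^2\Bigr\|_q
 \le\E\Bigl\|\sum_\alpha\varepsilon_\alpha x_\alpha\Bigr\|_p^2
 \le\kappa\Bigl(\Bigl\|\sum_\alpha|x_\alpha|^2\Bigr\|_q
       +\Bigl\|\sum_\alpha|x_\alpha^*|^2\Bigr\|_q\Bigr).
\end{equation}
We also use the inequality
\begin{equation}\label{eq:superadditive}
 \sum_i\|h_i\|_q^q\le\Bigl\|\sum_ih_i\Bigr\|_q^q
 \qquad(h_i\in L_q(W)_+).
\end{equation}
To see it, let \(x\) be the column with entries \(h_i^{1/2}\). Then
\(x^*x=\sum_ih_i\), the diagonal of \(xx^*\) is \((h_i)\), and taking
the diagonal is contractive in \(L_q\).

Suppose that \(L_p(M)\prec L_p(N)\). Choose a closed subspace
\(Y\subset L_p(N)\), a contraction \(Q:Y\to L_p(M)\), and
\(\Lambda\ge1\) such that each \(x\in L_p(M)\) has a preimage of norm at
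most \(\Lambda\|x\|_p\). Put
\[
 \widetilde N=N\oplus N^{\op},\qquad
 \widetilde y=(y,y^{\op})\in L_p(\widetilde N)\quad(y\in L_p(N)).
\]
Here \(y\mapsto y^{\op}\) is the canonical linear isometry onto
\(L_p(N^{\op})\), which preserves adjoints and reverses products.
Thus, \(|\widetilde y|^2=(|y|^2,(|y^*|^2)^{\op})\).

\begin{lemma}\label{lem:lifting}
Every finite family \((y_\alpha)\subset Y\) satisfies
\begin{equation}\label{eq:domination}
 \Bigl\|\sum_\alpha|Qy_\alpha|^2\Bigr\|_q
 \le2\kappa\Bigl\|\sum_\alpha|\widetilde y_\alpha|^2\Bigr\|_q.
\end{equation}
For every finite family \((x_\alpha)\subset L_p(M)\), there are
\(y_\alpha\in Y\) with \(Qy_\alpha=x_\alpha\) and
\begin{equation}\label{eq:lifting}
 \Bigl\|\sum_\alpha|\widetilde y_\alpha|^2\Bigr\|_q
 \le2\kappa\Lambda^2\Bigl(\Bigl\|\sum_\alpha|x_\alpha|^2\Bigr\|_q
       +\Bigl\|\sum_\alpha|x_\alpha^*|^2\Bigr\|_q\Bigr).
\end{equation}
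\end{lemma}

\begin{proof}
For \eqref{eq:domination}, apply the first inequality of
\eqref{eq:khintchine} in \(M\), the contractivity of \(Q\), and the
second inequality of \eqref{eq:khintchine} in \(N\).

For each choice of signs \(\varepsilon\), take a preimage
\(y(\varepsilon)\in Y\) of \(\sum_\alpha\varepsilon_\alpha x_\alpha\)
whose norm is at most
\(\Lambda\|\sum_\alpha\varepsilon_\alpha x_\alpha\|_p\).
Set \(y_\alpha=\E[\varepsilon_\alpha y(\varepsilon)]\). Then
\(Qy_\alpha=x_\alpha\). Expanding \(y(\varepsilon)\) in the Walsh system
gives the operator inequality
\(\sum_\alpha|\widetilde y_\alpha|^2\le\E|\widetilde y(\varepsilon)|^2\).
The right side has norm at most \(2\E\|y(\varepsilon)\|_p^2\), and
\eqref{eq:khintchine} gives \eqref{eq:lifting}.
\end{proof}

\subsection{Passing to the limit along finite-dimensional subalgebras}
The lifts in Lemma~\ref{lem:lifting} depend on the whole family, so
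they need not be compatible as the family grows. Their square functions,
however, lie in a fixed convex cone. This allows us to take weak limits
without losing the lower estimate \eqref{eq:domination}.

\begin{proposition}\label{prop:positive}
Suppose that \(L_p(M)\prec L_p(N)\), and put \(C=4\kappa\Lambda^2\).
Let \(\A=\bigcup_nA_n\) be an increasing union of finite-dimensional
\(*\)-subalgebras of \(M\), not necessarily unital. Let \((g_k)\) be a
finite or infinite sequence of orthogonal nonzero projections in \(\A\),
such that the unit of each \(A_n\) is the sum of those \(g_k\) that
belong to \(A_n\). Define \(u:\A\to L_q(M)\) in one of the following ways.
\begin{enumerate}
\item[(a)] The algebra \(M\) has a faithful normal semifinite trace
\(\tau\) that is finite on \(\A\), and \(u(a)=a\in L_q(M,\tau)\).
\item[(b)] The algebra \(M\) is properly infinite, \(D\in L_1(M)\) is the
density of a faithful normal state, and \(u(a)=D^{1/p}aD^{1/p}\).
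\end{enumerate}
Then there is a completely positive map
\(\Phi:\A\to L_q(\widetilde N)\) such that
\begin{equation}\label{eq:positive-bounds}
 \|\Phi(a)\|_q\ge C^{-1}\|u(a)\|_q\quad(a\in\A_+),\qquad
 \|\Phi(g_k)\|_q\le C\|u(g_k)\|_q\quad\text{for all }k.
\end{equation}
\end{proposition}

\begin{proof}
Consider the convex cone
\[
 \mathcal G=\Bigl\{\Bigl(\sum_\alpha|Qy_\alpha|^2,\
       \sum_\alpha|\widetilde y_\alpha|^2\Bigr):
       (y_\alpha)\text{ a finite family in }Y\Bigr\}
 \subset L_q(M)\oplus L_q(\widetilde N).
\]
By \eqref{eq:domination}, we have \(\|f\|_q\le C\|h\|_q\) for every
\((f,h)\) in the norm closure \(\overline{\mathcal G}\).
By convexity, \(\overline{\mathcal G}\) is weakly closed.

Fix \(n\), and write \(A_n=\bigoplus_v\M_{r_v}\), with central
projections \(1_v\). Choose matrix units \(e^v_{ij}\) so that each
\(g_k\in A_n\) is the sum of the \(e^v_{jj}\) over a set \(S_k\) of pairs
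\((v,j)\). We claim that there is a finite family
\(x^v_{lj}\in L_p(M)\) with
\begin{equation}\label{eq:kraus}
 u(e^v_{ij})=\sum_l(x^v_{li})^*x^v_{lj},\qquad
 \Bigl\|\sum_{(v,j)\in S_k}\sum_l x^v_{lj}(x^v_{lj})^*\Bigr\|_q
       \le\|u(g_k)\|_q.
\end{equation}
In case (a), take \(x^v_{lj}=r_v^{-1/2}e^v_{lj}\), \(1\le l\le r_v\).
The second sum in \eqref{eq:kraus} equals \(\sum_vt_v1_v\), where
\(t_v=\tau(g_k1_v)/\tau(1_v)\le1\), and
\(\sum_vt_v^q\tau(1_v)\le\tau(g_k)\).
In case (b), choose isometries \(s_1,\ldots,s_L\in M\) with orthogonal
ranges, and take \(x^v_{lj}=L^{-1/2}s_le^v_{1j}D^{1/p}\).
The second sum has the form \(L^{-1}\sum_ls_lb_ks_l^*\), where \(b_k\)
does not depend on \(L\). Its norm is \(L^{-1/q'}\|b_k\|_q\), so a large
\(L\) proves the claim.

For each \(k\), apply Lemma~\ref{lem:lifting} to the subfamily of those
\(x^v_{lj}\) with \((v,j)\in S_k\). Denote the lifts by \(y^v_{lj}\), and
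define a linear map on \(A_n\) by
\[
 \Phi_n(e^v_{ij})=\sum_l(\widetilde y^v_{li})^*\widetilde y^v_{lj}.
\]
Its Choi matrices are positive, so it is completely positive.
By \eqref{eq:lifting} and \eqref{eq:kraus}, we have
\(\|\Phi_n(g_k)\|_q\le C\|u(g_k)\|_q\) whenever \(g_k\in A_n\).
If \(a=\sum_{i,j}\overline{\xi_i}\xi_je^v_{ij}\) with scalars \(\xi_j\),
then
\[
 u(a)=\sum_l\Bigl|\sum_j\xi_jx^v_{lj}\Bigr|^2,\qquad
 \Phi_n(a)=\sum_l\Bigl|\sum_j\xi_j\widetilde y^v_{lj}\Bigr|^2.
\]
Every positive element of \(A_n\) is a sum of such elements. Hence,
\((u(a),\Phi_n(a))\in\mathcal G\) for all \(a\in(A_n)_+\).

Each \(a\in\A_+\) is dominated by a multiple of a finite sum of the
\(g_k\). Thus, \(\Phi_n(a)\) is defined for large \(n\) and is bounded in
the reflexive space \(L_q(\widetilde N)\). Let \(\Phi\) be the pointwise
weak limit of \((\Phi_n)\) along a free ultrafilter. It is completely
positive and satisfies the upper bounds in \eqref{eq:positive-bounds}.
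The lower bound holds because
\((u(a),\Phi(a))\in\overline{\mathcal G}\) for \(a\in\A_+\).
\end{proof}

\section{Obstructions for semifinite algebras}\label{sec:semifinite}

\subsection{Images of random minimal projections}
Let \(A=\mathbb C^m\otimes\M_n\). Choose a random minimal projection
\(e\in A\) by selecting one of the \(m\) summands uniformly, and then a
rank-one projection in it with unitarily invariant distribution.
For a positive map \(\Phi:A\to L_q(W)\), define
\[
 V(\Phi)=(mn)^{1/q}\,\E\|\Phi(e)\|_q.
\]
If \(\tau\) is the uniform tracial state on \(A\), then
\(\|e\|_{L_q(\tau)}=(mn)^{-1/q}\). Therefore, a lower estimate as in
\eqref{eq:positive-bounds} implies \(V(\Phi)\ge C^{-1}\).

\begin{lemma}\label{lem:random}
Let \(\Phi:A\to L_q(W)\) be positive.
\begin{enumerate}
\item We have \(V(\Phi)\le\|\Phi(1)\|_q\).
\item If \(W\) is finite-dimensional, with trace \(\Tr\) equal to one on
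minimal projections, then \(V(\Phi)\le(mn)^{-1/q'}\Tr\Phi(1)\).
\item If \(W\) is subhomogeneous of degree at most \(k\), then
\(V(\Phi)\le\Gamma(q+1)^{1/q}(k/n)^{1/q'}\|\Phi(1)\|_q\).
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:superadditive} to the images of a partition of unity
into \(mn\) minimal projections, rotated by a Haar unitary of \(A\).
Averaging gives \(mn\,\E\|\Phi(e)\|_q^q\le\|\Phi(1)\|_q^q\), which
proves~(1). Part~(2) follows from \(\|\Phi(e)\|_q\le\Tr\Phi(e)\) and
\(\E e=(mn)^{-1}1\).

For~(3), regard \(L_q(W)\) as a space of functions on a measure space
\(\Omega\), with values in \(k\times k\) matrices. For almost every
\(\omega\), the functional \(\phi_\omega(a)=\Tr(\Phi(a)(\omega))\) is
positive on \(A\). Let \(\xi\) be uniform on the unit sphere of
\(\mathbb C^n\). The polar decomposition of a complex Gaussian vector,
together with Jensen's inequality, gives
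\(\E|\xi_1|^{2q}\le\Gamma(q+1)n^{-q}\).
Diagonalize \(\phi_\omega\) on each summand \(1_lA\) and use
Minkowski's inequality. We obtain
\[
 \E\,\phi_\omega(e)^q
 \le\frac{\Gamma(q+1)}{mn^q}\sum_{l=1}^m\phi_\omega(1_l)^q
 \le\frac{\Gamma(q+1)}{mn^q}\,\phi_\omega(1)^q.
\]
Every positive \(h\in\M_k\) satisfies
\(\Tr h^q\le(\Tr h)^q\le k^{q-1}\Tr h^q\). Integration over \(\Omega\)
now gives
\(mn\,\E\|\Phi(e)\|_q^q\le\Gamma(q+1)(k/n)^{q-1}\|\Phi(1)\|_q^q\).
\end{proof}

For \(P=\mathbb C\), \(L_\infty\) or \(R\), let \(P_j\subset P\) be,
respectively, \(\mathbb C\), the dyadic step functions of level \(j\),
or the usual copy of \(\M_{2^j}\). Given a positive map \(\Phi\) on
\(\bigcup_jP_j\otimes\M_n\), write \(V_j(\Phi)\) for the value of \(V\)
on its restriction to \(P_j\otimes\M_n\).

\begin{lemma}\label{lem:vanishing}
Let \(\Phi:\bigcup_jP_j\otimes\M_n\to L_q(W)\) be positive.
Suppose that \(P=L_\infty\) and \(W\) is atomic, or that \(P=R\) and
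\(W\) is of type I. Then \(V_j(\Phi)\to0\) as \(j\to\infty\).
\end{lemma}

\begin{proof}
There are projections of \(W\) increasing to \(1\) whose corners are
finite-dimensional in the first case and subhomogeneous in the second.
Given \(\epsilon>0\), choose such a projection \(f\) with
\(\|f^\perp\Phi(1)f^\perp\|_q<\epsilon\).
Since \(h\le2fhf+2f^\perp hf^\perp\) for \(h\ge0\),
Lemma~\ref{lem:random}(1) gives
\[
 V_j(\Phi)\le2V_j(f\Phi(\cdot)f)+2\epsilon.
\]
The first term tends to zero by part~(2) or part~(3) of
Lemma~\ref{lem:random}, respectively.
\end{proof}

\subsection{Positive maps from infinite matrices into a finite algebra}
Let \(\M_\infty\subset B(\ell_2)\) be the algebra of matrices with
finitely many nonzero entries, and put
\(p_k=\sum_{2^k\le j<2^{k+1}}e_{jj}\) for \(k\ge0\).

\begin{lemma}\label{lem:finite}
Let \(W\) be finite, and let \(\Psi:\M_\infty\to L_q(W)\) be a positive
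map with \(\|\Psi(p_k)\|_q\le C2^{k/q}\) for all \(k\).
For every \(\epsilon>0\), there is a rank-one projection
\(e\in\M_\infty\) with \(\|\Psi(e)\|_q<\epsilon\).
\end{lemma}

\begin{proof}
Fix a faithful normal tracial state \(\tau\) on \(W\), and put
\(h_j=\Psi(e_{jj})\). Over \(2^k\le j<2^{k+1}\), the average of
\(\|h_j\|_q\) is at most \(C\), by \eqref{eq:superadditive}, and the
average of \(\tau(h_j)\) is at most \(C2^{-k/q'}\).
One of these indices therefore satisfies
\(\|h_j\|_q+2^{k/q'}\tau(h_j)\le2C\).
Keeping one such index for each \(k\) and relabelling, we may assume that
\[
 \|h_j\|_q\le2C,\qquad\tau(h_j)\longrightarrow0.
\]
In particular, \((h_j)\) is weakly null in \(L_q(W)\).

Put \(b_{ij}=\Psi(e_{ij}+e_{ji})\) for \(i<j\). We claim that
\(\|b_{ij}\|_q\to0\) as \(j\to\infty\), for each fixed \(i\).
For \(z\in L_{q'}(W)_+\), the functional \(\tau(z\Psi(\cdot))\) is
positive, so
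\begin{equation}\label{eq:cauchy-schwarz}
 |\tau(zb_{ij})|\le2\tau(zh_i)^{1/2}\tau(zh_j)^{1/2}.
\end{equation}
Let \(\|z\|_{q'}\le1\) and \(t>0\). The projection
\(f=1_{(t,\infty)}(z)\) has trace at most \(t^{-q'}\).
Applying \eqref{eq:cauchy-schwarz} to \(zf^\perp\) and to \(zf\) gives
\[
 |\tau(zb_{ij})|\le2\bigl(2Ct\,\tau(h_j)\bigr)^{1/2}
                  +2\bigl(2C\,m_i(t)\bigr)^{1/2},
\]
where \(m_i(t)\) is the supremum of \(\|f'h_i\|_q\) over all projections
\(f'\) with \(\tau(f')\le t^{-q'}\). Approximation of \(h_i\) by bounded
operators shows that \(m_i(t)\to0\) as \(t\to\infty\).
Since \(b_{ij}\) is self-adjoint, \(\|b_{ij}\|_q\) is at most twice the
supremum of the left side over \(z\). Letting \(j\to\infty\) and then
\(t\to\infty\) proves the claim.

After passing to a further subsequence, we have
\(\sum_{i<j}\|b_{ij}\|_q<\epsilon/2\). Mazur's lemma gives a finite
convex combination with \(\|\sum_jw_jh_j\|_q<\epsilon/2\).
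The rank-one projection \(e=\sum_{i,j}\sqrt{w_iw_j}\,e_{ij}\) satisfies
\[
 \|\Psi(e)\|_q
 =\Bigl\|\sum_jw_jh_j+\sum_{i<j}\sqrt{w_iw_j}\,b_{ij}\Bigr\|_q<\epsilon.
 \qedhere
\]
\end{proof}

\subsection{The seven excluded forms}

\begin{proposition}\label{prop:seven}
If \(M\) and \(N\) are as in one row of the table in
Theorem~\ref{thm:criterion}, then \(L_p(M)\not\prec L_p(N)\).
\end{proposition}

\begin{proof}
Suppose that \(L_p(M)\prec L_p(N)\). The algebra \(\widetilde N\) has the
same excluded form as \(N\). We use Proposition~\ref{prop:positive}(a).
The constant \(C\) there does not depend on \(\A\).

In rows~1 and~4, take \(P=M\), \(\A=\bigcup_jP_j\) and the single
projection \(g_1=1\). The resulting map satisfies
\(V_j(\Phi)\ge C^{-1}\) for all \(j\), contrary to
Lemma~\ref{lem:vanishing}.

In rows~2 and~3, we have \(M=P\bar\otimes\mathbb K\), with
\(P=\mathbb C\) or \(L_\infty\). Give each summand \(P\otimes\M_n\) its
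normalized trace. Fix \(n\), take \(\A=\bigcup_jP_j\otimes\M_n\), and
let \(g_1\) be its unit. Write \(\Phi=\Phi'+\Phi''\) according to the
subhomogeneous summand of \(\widetilde N\), of degree at most \(k\), and
the atomic summand. In row~2, we have \(\Phi''=0\).
Lemma~\ref{lem:random}(3) gives
\[
 C^{-1}\le V_j(\Phi)\le C\,\Gamma(q+1)^{1/q}(k/n)^{1/q'}+V_j(\Phi'').
\]
The last term tends to zero as \(j\to\infty\), by
Lemma~\ref{lem:vanishing}. For large \(n\), this is a contradiction.

In rows~5--7, we have \(M=P\bar\otimes B(\ell_2)\), with the product of
the tracial state and the usual trace. Take
\(A_n=P_n\otimes\M_{2^n-1}\) and \(g_k=1\otimes p_k\).
Write \(\Phi=\Phi'+\Phi''\), where \(\Phi'\) is the component in the
finite summand of \(\widetilde N\). In row~5, we have \(\Phi''=0\).
Lemma~\ref{lem:finite} supplies a rank-one projection \(e\in\M_\infty\)
with \(\|\Phi'(1\otimes e)\|_q<(2C)^{-1}\).
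Restrict \(\Phi\) to \(\bigcup_jP_j\otimes e\), which has total trace
one. By Lemma~\ref{lem:random}(1),
\[
 C^{-1}\le V_j(\Phi(\cdot\otimes e))
       \le(2C)^{-1}+V_j(\Phi''(\cdot\otimes e)).
\]
Again the last term tends to zero by Lemma~\ref{lem:vanishing}.
\end{proof}

\section{Recovering a map of flows from a completely positive map}
\label{sec:flows}

\subsection{Spectral functionals}
Let \(W\) be a von Neumann algebra, and let \(\tau\) be the canonical
trace on \(\core(W)\), with \(\tau\circ\theta_t=e^{-t}\tau\).
The density \(h_\beta\) of \(\beta\in W_*^+\) satisfies
\(\theta_t(h_\beta)=e^{-t}h_\beta\). Haagerup and St{\o}rmer~\cite{HS}
associate with \(\beta\) the normal functional
\[
 \widehat\beta(z)=\tau\bigl(z\,1_{(1,\infty)}(h_\beta)\bigr)
 \qquad(z\in\Zc(W)).
\]
It is additive on functionals with orthogonal supports. It does not
change when \(h_\beta\) is replaced by \(vh_\beta v^*\), where \(v\in W\)
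is a partial isometry and \(v^*v\) dominates the support of \(\beta\).
Moreover \cite{HS},
\begin{equation}\label{eq:spectral}
 \widehat\beta(1)=\beta(1),\qquad
 \widehat{w\beta}=w\,\widehat\beta\circ\theta_{\log w}\quad(w>0),\qquad
 \|\widehat\beta-\widehat\gamma\|\le\|\beta-\gamma\|.
\end{equation}
Below, \(\wedge\) denotes the minimum in the Banach lattice \(\Zc(W)_*\).

\begin{lemma}\label{lem:overlap}
For every \(c>0\), there is \(\delta=\delta(c,q)>0\) such that normal
states \(\beta,\gamma\) on \(W\) with
\(\tr(h_\beta^{1/q'}h_\gamma^{1/q})\ge c\) satisfy
\((\widehat\beta\wedge\widehat\gamma)(1)\ge\delta\).
\end{lemma}

\begin{proof}
For \(1<s<\infty\), there is \(\alpha(s)>0\) such that
\(\|eh_\beta^{1/s}\|_s\le\beta(e)^{\alpha(s)}\) for every projection
\(e\) and every normal state \(\beta\). For \(s\le2\), H\"older's
inequality gives this with \(\alpha(s)=1/2\). For \(s>2\), iterate the
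estimate \(\|eh_\beta^{1/s}\|_s^2\le\|eh_\beta^{2/s}\|_{s/2}\).

Let \(e\) be the support of the positive part of \(\beta-\gamma\), and put
\(\epsilon=\beta(e^\perp)+\gamma(e)=1-\frac12\|\beta-\gamma\|\).
Inserting \(1=e^\perp+e\) between the two densities, we obtain
\[
 c\le\|h_\beta^{1/q'}e^\perp\|_{q'}+\|eh_\gamma^{1/q}\|_q
  \le\epsilon^{\alpha(q')}+\epsilon^{\alpha(q)}.
\]
Thus, \(\epsilon\) is bounded below in terms of \(c\) and \(q\).
By \eqref{eq:spectral},
\((\widehat\beta\wedge\widehat\gamma)(1)
=1-\frac12\|\widehat\beta-\widehat\gamma\|\ge\epsilon\).
\end{proof}

\subsection{From a subquotient to an equivariant Markov map}
We use the following result of Gao, Huang and Zhu
\cite[Lemma~3.1]{GHZ}. Every hyperfinite type~III algebra \(M\) has a
faithful normal state \(\varphi\) and an increasing sequence of unital
finite-dimensional \(\sigma^\varphi\)-invariant subalgebras \(A_n\) that
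generate \(M\).

\begin{proposition}\label{prop:markov}
Let \(M\) be a nonzero hyperfinite algebra of type III.
If \(L_p(M)\prec L_p(N)\), then \(\F(N)\to\F(M)\).
\end{proposition}

\begin{proof}
It suffices to find a nonzero central projection \(e\in M\) with
\(\F(N)\to\F(eM)\). Indeed, this conclusion then applies to every nonzero
central summand of \(M\). A maximal orthogonal family of such projections
has sum \(1\), and we may add the corresponding Markov maps.

Let \(C\) be as in Proposition~\ref{prop:positive}. Put \(c=C^{-2}\),
and choose \(k\) with \(k^{-1/q'}\le c/(2\kappa)\).
Take \(\varphi\) and \((A_n)\) as above. Since \(M\cong M\otimes\M_k\),
we may tensor both with \(\M_k\) and its tracial state. Then every
eigenvalue of the density of \(\varphi\) on a summand of \(A_n\) has
multiplicity at least \(k\).
Let \(D=h_\varphi\) and \(W=\widetilde N\bar\otimes B(\ell_2)\), and
regard \(L_q(\widetilde N)\) as a corner of \(L_q(W)\).
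Proposition~\ref{prop:positive}(b), with \(g_1=1\), gives after
normalization a completely positive map \(\Phi:\bigcup_nA_n\to L_q(W)\)
such that
\begin{equation}\label{eq:normalized}
 \|\Phi(1)\|_q=1,\qquad
 \|\Phi(a)\|_q\ge c\,\|D^{1/p}aD^{1/p}\|_q\quad(a\ge0).
\end{equation}
Let \(\psi\) be the normal state on \(W\) with density \(\Phi(1)^q\).
This state does not depend on \(n\).

\smallskip
\noindent\emph{A state attached to each matrix summand.}
Fix \(n\). Choose matrix units \(e^v_{ij}\) of \(A_n\) that diagonalize
the density of \(\varphi|_{A_n}\), and let \(1_v\) be the unit of the
summand \(v\). Put
\[
 d_{v,i}=\varphi(e^v_{ii}),\qquad
 w_{v,i}=d_{v,i}/\varphi(1_v)\le1/k.
\]
We omit \(v\) while working in one summand. Modular invariance of
\(A_n\) gives \(D^{it}e_{ij}D^{-it}=(d_i/d_j)^{it}e_{ij}\), and hence
\begin{equation}\label{eq:commutation}
 D^{1/p}e_{ij}=(d_i/d_j)^{1/p}e_{ij}D^{1/p}.
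\end{equation}
The matrix \([\Phi(e_{ij})]\) is positive. Let \([T_{li}]\) be its square
root, and put \(Z_i=\sum_ls_lT_{li}\), where the \(s_l\in W\) are
isometries with orthogonal ranges. Then \(\Phi(e_{ij})=Z_i^*Z_j\).
Set \(Y_i=d_i^{-1/p}Z_i\in L_p(W)\).

For a unit vector \(\xi\), let \(b=\sum_j\xi_jd_j^{-1/p}e_{1j}\).
By \eqref{eq:commutation},
\[
 \|bD^{1/p}\|_p=d_1^{-1/p}\Bigl\|D^{1/p}\sum_j\xi_je_{1j}\Bigr\|_p
              =d_1^{-1/p}\|D^{1/p}e_{11}\|_p=1.
\]
Since \(\Phi(b^*b)=|\sum_j\xi_jY_j|^2\), it follows from
\eqref{eq:normalized} that \(\|\sum_j\xi_jY_j\|_p^2\ge c\).
Take \(\xi_j=\varepsilon_j\sqrt{w_j}\) with random signs. By
\eqref{eq:khintchine},
\begin{equation}\label{eq:row-column}
 c/\kappa\le\Bigl\|\sum_iw_iY_i^*Y_i\Bigr\|_q+\|\rho_v\|_q,
 \qquad\text{where }\rho_v=\sum_iw_iY_iY_i^*.
\end{equation}
The first sum satisfies
\[
 \sum_iw_iY_i^*Y_i=\varphi(1_v)^{-1/q}\sum_iw_i^{1/q'}\Phi(e_{ii})
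 \le k^{-1/q'}\varphi(1_v)^{-1/q}\Phi(1_v).
\]
H\"older's inequality and \eqref{eq:superadditive} give
\(\sum_v\varphi(1_v)^{1/q'}\|\Phi(1_v)\|_q\le1\).
Multiplying \eqref{eq:row-column} by \(\varphi(1_v)\) and summing over
\(v\), we obtain
\begin{equation}\label{eq:row-mass}
 \sum_v\varphi(1_v)\|\rho_v\|_q\ge c/\kappa-k^{-1/q'}\ge c/(2\kappa).
\end{equation}
Let \(\eta_v\) be the normal state on \(W\) with density
\(H_v=\rho_v^q/\|\rho_v\|_q^q\). If \(\rho_v=0\), let \(\eta_v\) be any
normal state, with density \(H_v\). In either case,
\(\tr(H_v^{1/q'}\rho_v)=\|\rho_v\|_q\).

\smallskip
\noindent\emph{Comparison with the fixed state.}
Choose isometries \(t_{v,i}\in W\) with orthogonal ranges, and put
\[
 H=\sum_{v,i}d_{v,i}\,t_{v,i}H_vt_{v,i}^*,\qquad
 Z=\sum_{v,i}t_{v,i}Z_{v,i}.
\]
Then \(H\) is the density of a normal state. By \eqref{eq:spectral}, its
spectral functional is
\begin{equation}\label{eq:level-functional}
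 \mu_n=\sum_{v,i}d_{v,i}\,\widehat{\eta_v}\circ\theta_{\log d_{v,i}}.
\end{equation}
We have \(Z^*Z=\Phi(1)\). The polar decomposition of \(Z\) shows that
\((ZZ^*)^q\) is the density of a state with spectral functional
\(\widehat\psi\). Furthermore,
\[
 \tr(H^{1/q'}ZZ^*)
 =\sum_{v,i}d_{v,i}^{1/q'}\tr(H_v^{1/q'}Z_{v,i}Z_{v,i}^*)
 =\sum_v\varphi(1_v)\tr(H_v^{1/q'}\rho_v).
\]
By \eqref{eq:row-mass} and Lemma~\ref{lem:overlap}, there is
\(\delta>0\), independent of \(n\), such that
\begin{equation}\label{eq:uniform-overlap}
 (\mu_n\wedge\widehat\psi)(1)\ge\delta.
\end{equation}

\smallskip
\noindent\emph{Construction of the equivariant map.}
The element \(d=\sum_{v,i}d_{v,i}e^v_{ii}\) commutes with \(D\), and
\(d^{it}\) and \(D^{it}\) induce the same automorphism of \(A_n\).
Thus, the self-adjoint operator \(S_n=\log D-\log d\), affiliated with
\(\core(M)\), commutes with \(A_n\) and with all \(D^{it}\). It satisfies
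\(\theta_t(S_n)=S_n-t\). Define
\[
 K_n:\Zc(W)\longrightarrow\core(M),\qquad
 K_n(z)=\sum_v1_v\,f_{v,z}(S_n),\qquad
 f_{v,z}(s)=\widehat{\eta_v}(\theta_{-s}(z)).
\]
The map \(K_n\) is unital, positive and equivariant. Its range commutes
with \(A_n\) and with all \(D^{it}\).

Consider the normal state \(\omega(x)=\tau(x\,1_{(1,\infty)}(D))\) on
\(\core(M)\). For \(s\in\mathbb R\), we have
\(\tau(e^v_{ii}1_{(e^s,\infty)}(D))=d_{v,i}e^{-s}\). Consequently,
\begin{equation}\label{eq:state-of-map}
 \omega(K_n(z))
 =\sum_{v,i}d_{v,i}\int_0^\infty f_{v,z}(s-\log d_{v,i})e^{-s}\,ds
 \overset{\eqref{eq:level-functional}}{=}
 \int_0^\infty\mu_n(\theta_{-s}(z))e^{-s}\,ds.
\end{equation}
Let \(K\) be the pointwise ultraweak limit of \((K_n)\) along a free
ultrafilter. It is unital, positive and equivariant. The algebras \(A_n\)
and the unitaries \(D^{it}\) generate \(\core(M)\), so \(K\) takes values
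in \(\Zc(M)\).

The order interval \([0,\widehat\psi]\subset\Zc(W)_*\) is weakly compact.
Along the same ultrafilter, \(\mu_n\wedge\widehat\psi\) therefore
converges weakly to a positive normal functional \(\nu\).
By \eqref{eq:uniform-overlap} and \eqref{eq:state-of-map},
\[
 \nu(1)\ge\delta,\qquad
 \omega\circ K\ge\int_0^\infty(\nu\circ\theta_{-s})\,e^{-s}\,ds.
\]
The integral is a nonzero normal functional. Hence, the normal part
\(K^{\mathrm n}\) in the decomposition of \(K\) into normal and singular
parts is nonzero. It is positive, and it is equivariant by uniqueness of
this decomposition. In particular, \(K^{\mathrm n}(1)\) belongs to
\(\Zc(M)^\theta=Z(M)\). For small \(\epsilon>0\), the projection
\(e=1_{[\epsilon,\infty)}(K^{\mathrm n}(1))\) is nonzero, and
\begin{equation}\label{eq:normalization}
 z\longmapsto\bigl(eK^{\mathrm n}(1)\bigr)^{-1}eK^{\mathrm n}(z)
\end{equation}
is an equivariant Markov map \(\Zc(W)\to\Zc(eM)\).

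Finally, tensoring with \(B(\ell_2)\) and passing to the opposite algebra
do not change the flow of weights; for the latter, see
\cite[Section~2.3]{GHZ}. Thus, \(\F(W)=\F(N)\oplus\F(N)\).
Composition with the diagonal inclusion gives \(\F(N)\to\F(eM)\).
\end{proof}

\section{Complemented embeddings and the order of the isomorphism classes}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:criterion}]
The conditions on \(M\) and \(N\) do not involve \(p\), and \(\prec\) is
preserved by duality. Propositions~\ref{prop:seven} and~\ref{prop:markov}
therefore prove their necessity for all \(1<p<\infty\), \(p\ne2\).
It remains to construct the \(1\)-complemented embeddings.

For part~(1), it suffices to realize \(M\) as the range of a faithful
normal conditional expectation on a corner of \(N\). An algebra without
type~I summand contains \(R\) with such an expectation
\cite[Theorem~3.5 and its proof]{PX}. Hence, a summand of \(N\) of type
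\(\mathrm{II}_\infty\) or III contains \(R\bar\otimes B(\ell_2)\) with
expectation, which settles all seven rows. A summand of type
\(\mathrm{II}_1\) settles rows~1--4. In the remaining cases, we use the
type~I part of \(N\). It is a direct sum of algebras \(B(\ell_2^n)\) and
\(L_\infty\bar\otimes B(\ell_2^n)\), with \(1\le n\le\infty\).
Call the summands of the second kind diffuse. If \(N\) is not of the
excluded form, then it has
\begin{itemize}
\item a diffuse summand, in row~1;
\item summands with unbounded or infinite \(n\), in row~2;
\item diffuse summands with unbounded or infinite \(n\), in row~3;
\item a summand with \(n=\infty\), in row~5;
\item a diffuse summand with \(n=\infty\), in row~6.
\end{itemize}
Each of these gives the required inclusion. Rows~4 and~7 do not occur
among the remaining cases.

For part~(2), let \(K:\Zc(N)\to\Zc(M)\) be an equivariant Markov map.
Write \(N=N_1\oplus N_2\), with \(N_1\) semifinite and \(N_2\) of
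type~III. We claim that \(K(1_{N_1})=0\). Otherwise, \(N_1\ne0\), and
\(\Zc(N_1)\) contains a unital copy of \(L_\infty(\mathbb R)\) with the
action \((\theta_tf)(s)=f(s-t)\). Normalizing as in
\eqref{eq:normalization}, we obtain a nonzero central projection
\(e\in M\) and an equivariant Markov map
\(L_\infty(\mathbb R)\to\Zc(eM)\). This map is given by a measurable
family of probability measures on \(\mathbb R\). Their smallest medians
define a self-adjoint operator \(S\), affiliated with \(\Zc(eM)\), such
that \(\theta_t(S)=S-t\). If \(D\) is the density of a faithful normal
state on \(eM\), then the unitaries \(D^{it}\exp(-itS)\) are fixed by
\(\theta\). They form a continuous group in \(eM\) that implements the
modular group. Thus, \(eM\) is semifinite, a contradiction.

It follows that \(N_2\ne0\) and \(\F(N_2)\to\F(M)\).
By \cite[Lemma~3.1 and Proposition~3.2]{GHZ}, for type~III algebras \(M\)
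and \(N_2\) with \(M\) hyperfinite, such a map yields an isometric
embedding of \(L_p(M)\) onto a \(1\)-complemented subspace of
\(L_p(N_2)\). This proves part~(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the implication from (1) to (4) requires proof, and we may assume
that \(M\) is infinite-dimensional. By \cite[Theorem~5.1]{HRS}, an
infinite-dimensional \(L_p\)-space of a hyperfinite semifinite algebra is
isomorphic to \(\ell_p\), to one of the seven spaces in
Theorem~\ref{thm:criterion}(1), or to a direct sum of two of those seven.
A finite-dimensional summand is absorbed by any infinite-dimensional
\(L_p\)-space, since the latter contains a complemented copy of
\(\ell_p\). Therefore,
\[
 L_p(M)\simeq X_1\oplus\cdots\oplus X_m,
\]
where each \(X_i\) is \(\ell_p\) or one of the spaces covered by
Theorem~\ref{thm:criterion}. Each \(X_i\) is isomorphic to its square.
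For properly infinite algebras, this follows by splitting \(1\) into two
projections equivalent to \(1\). For the other algebras, it follows from
Pe{\l}czy\'nski's decomposition method, as in \cite{HRS}.

Put \(Y=L_p(N)\). Condition~(1) gives \(X_i\prec Y\), so \(X_i\) is
isomorphic to a complemented subspace of \(Y\) by
Theorem~\ref{thm:criterion}. For \(X_i=\ell_p\), this holds because \(N\)
is infinite-dimensional. Writing \(Y\simeq X_i\oplus Y_i\), we obtain
\(X_i\oplus Y\simeq X_i\oplus X_i\oplus Y_i\simeq Y\).
Absorbing the \(X_i\) one at a time gives
\begin{equation}\label{eq:absorption}
 L_p(M)\oplus L_p(N)\simeq L_p(N),
\end{equation}
which proves (4).
\end{proof}

\begin{corollary}\label{cor:diagram}
Let \(1<p<\infty\), \(p\ne2\), and let \(X,Y\) be distinct spaces among
the thirteen in \cite[Theorem~5.1]{HRS}. Then \(X\) embeds into \(Y\) if
and only if \(X\prec Y\), and this holds if and only if a descending path
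leads from \(X\) to \(Y\) in \cite[Figure~1]{HRS}.
\end{corollary}

\begin{proof}
The first equivalence is contained in Theorem~\ref{thm:main}.
For \(p<2\), the diagram describes the embeddings by \cite{HRS}, so it
describes \(\prec\). The latter relation is unchanged when \(p\) is
replaced by its conjugate exponent.
\end{proof}

\begin{corollary}\label{cor:mutual}
Let \(1<p<\infty\), and let \(M,N\) be hyperfinite. If each of \(L_p(M)\)
and \(L_p(N)\) is isomorphic to a subquotient of the other, then
\(L_p(M)\simeq L_p(N)\).
\end{corollary}

\begin{proof}
For \(p=2\), or in finite dimensions, compare dimensions. Otherwise,
apply \eqref{eq:absorption} in both directions.
\end{proof}

\begin{corollary}\label{cor:semifinite}
Let \(1<p<\infty\), \(p\ne2\), and let \(M\) be a type III factor, not
necessarily hyperfinite. If \(L_p(M)\prec L_p(N)\), then
\(\F(N)\to\F(M)\). In particular, \(N\) is not semifinite.
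\end{corollary}

\begin{proof}
There is a hyperfinite type~III factor \(M_0\) with the same flow of
weights as \(M\) \cite[Chapter~XVIII]{Takesaki}.
Theorem~\ref{thm:criterion}(2) gives \(L_p(M_0)\prec L_p(M)\), and hence
\(L_p(M_0)\prec L_p(N)\). The same theorem now gives
\(\F(N)\to\F(M_0)\cong\F(M)\). Its proof shows that \(N\) has a nonzero
type~III summand.
\end{proof}

A real interpolation space \((X_0,X_1)_{\vartheta,p}\) is a subquotient
of \(\ell_p(X_0)\oplus\ell_p(X_1)\). Thus, by
Corollary~\ref{cor:semifinite}, the \(L_p\)-space of a type~III factor
cannot be obtained by this method from subspaces of semifinite
\(L_p\)-spaces with the same exponent \(p\ne2\).
Theorem~\ref{thm:main} fails at \(p=1\), since every separable Banach
space is a quotient of \(\ell_1\). We do not know whether it remains true
when \(M\) is not hyperfinite. In particular, our argument does not
decide whether the \(L_p\)-space of a free group factor is a subquotient
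of \(L_p(R)\).

\begin{thebibliography}{99}
\bibitem{AL} J. Arazy and J. Lindenstrauss,
\emph{Some linear topological properties of the spaces \(C_p\) of
operators on Hilbert space}, Compositio Math. \textbf{30} (1975), 81--111.
\bibitem{GH} C. Gao and J. Huang,
\emph{Isomorphic embeddings and subspaces of noncommutative
\(L_p\)-spaces}, arXiv:2611.40414 (2026).
\bibitem{GHZ} C. Gao, J. Huang and Y. Zhu,
\emph{Banach isomorphism between separable \(L_p\)-spaces,
\(1\le p\ne2<\infty\), associated with hyperfinite type III von Neumann
algebras}, arXiv:2611.13507 (2026).
\bibitem{HM} U. Haagerup and M. Musat,
\emph{Classification of hyperfinite factors up to completely bounded
isomorphism of their preduals},
J. Reine Angew. Math. \textbf{630} (2009), 141--176.
\bibitem{HRS} U. Haagerup, H. P. Rosenthal and F. A. Sukochev,
\emph{Banach embedding properties of non-commutative \(L^p\)-spaces},
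Mem. Amer. Math. Soc. \textbf{163} (2003), no. 776.
\bibitem{HS} U. Haagerup and E. St{\o}rmer,
\emph{Equivalence of normal states on von Neumann algebras and the flow
of weights}, Adv. Math. \textbf{83} (1990), 180--262.
\bibitem{HOS} R. Haydon, E. Odell and Th. Schlumprecht,
\emph{Small subspaces of \(L_p\)},
Ann. of Math. (2) \textbf{173} (2011), 169--209.
\bibitem{HuangSukochev} J. Huang and F. Sukochev,
\emph{\(L_p\)-spaces, \(0<p\ne2<\infty\), associated with type III and
semifinite von Neumann algebras are not isomorphic},
arXiv:2610.11055 (2026).
\bibitem{JMST} W. B. Johnson, B. Maurey, G. Schechtman and L. Tzafriri,
\emph{Symmetric structures in Banach spaces},
Mem. Amer. Math. Soc. \textbf{19} (1979), no. 217.
\bibitem{JO} W. B. Johnson and E. Odell,
\emph{Subspaces and quotients of \(\ell_p\oplus\ell_2\) and \(X_p\)},
Acta Math. \textbf{147} (1981), 117--147.
\bibitem{LP} F. Lust-Piquard,
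\emph{In\'egalit\'es de Khintchine dans \(C_p\) \((1<p<\infty)\)},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{303} (1986), 289--292.
\bibitem{McCarthy} C. A. McCarthy, \emph{\(c_p\)},
Israel J. Math. \textbf{5} (1967), 249--271.
\bibitem{Pisier} G. Pisier,
\emph{Some results on Banach spaces without local unconditional
structure}, Compositio Math. \textbf{37} (1978), 3--19.
\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative \(L^p\)-spaces},
in: Handbook of the Geometry of Banach Spaces, Vol.~2, North-Holland,
Amsterdam, 2003, 1459--1517.
\bibitem{Rosenthal} H. P. Rosenthal,
\emph{On the subspaces of \(L^p\) \((p>2)\) spanned by sequences of
independent random variables}, Israel J. Math. \textbf{8} (1970), 273--303.
\bibitem{Sukochev} F. A. Sukochev,
\emph{Non-isomorphism of \(L_p\)-spaces associated with finite and
infinite von Neumann algebras},
Proc. Amer. Math. Soc. \textbf{124} (1996), 1517--1527.
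\bibitem{Takesaki} M. Takesaki, \emph{Theory of Operator Algebras III},
Springer, Berlin, 2003.
\bibitem{Xu} Q. Xu,
\emph{Embedding of \(C_q\) and \(R_q\) into noncommutative
\(L_p\)-spaces, \(1\le p<q\le2\)},
Math. Ann. \textbf{335} (2006), 109--131.
\end{thebibliography}
\end{document}
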